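\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Tt{{\mathbb T}}
\def\Pp{{\mathbb P}}
\def\F{{\mathcal F}}
\def\bx{{\bf x}}
\def\by{{\bf y}}
\def\sA{{\sf A}}
\def\sB{{\sf B}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Periods of maximizing orbits in smooth families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hunt and Ott conjectured in 1996 that, in a typical family of smooth functions over a chaotic system, the measure of the parameters whose \textit{maximizing orbit} has period larger than $p$ is exponentially small in $p$. We prove this for prevalent one-parameter families of $C^r$ functions, $2\le r<\infty$, over every $C^2$ expanding map of the circle. We then show that the law is false when several parameters are allowed. Every smooth surface diffeomorphism of positive entropy carries an open set of finite-parameter families for which this measure is at least $e^{-Cp/\log p}$, and at least $e^{-C\sqrt p}$ if the diffeomorphism preserves area.
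\end{abstract}

\tableofcontents

\section{Introduction}

Questions on the control of chaos and on riddled basins led Hunt and Ott \cite{HO1,HO2} to ask which orbit of a chaotic system gives the largest time average to a smooth function. Their experiments suggested two answers. The first is qualitative: the best orbit is typically periodic. The second is quantitative: as the function varies with a parameter, long periods are exponentially rare. Much is now known about the first. The second, which Bochi \cite[Section 1]{Boc} records as open for typical parameterized families, is the subject of this paper.

Let $T$ be a continuous map of a compact manifold, and let $\beta(f)$ be the largest integral of a continuous function $f$ against a $T$-invariant probability measure. The measures that attain $\beta(f)$ are called {\bf maximizing}, and the union $K(f)$ of their supports is the {\bf Mather set}. It is compact, and $TK(f)=K(f)$. We set $\per(f)=\#K(f)$ if $K(f)$ is a single periodic orbit, and $\per(f)=\infty$ otherwise. A {\bf $C^r$ family with $q$ parameters} is a $C^r$ function $(t,x)\mapsto f_t(x)$, where $t\in[0,1]^q$.

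\begin{definition}
A family $(f_t)$ obeys the {\bf exponential law} if there are $C,c>0$ such that
\[
\Leb\{t;\ \per(f_t)>p\}\le Ce^{-cp}\quad\hbox{for all } p\ge1.
\]
\end{definition}

The model example is $f_t(x)=\cos2\pi(x-t)$ over the doubling map of $\Tt=\R/\mathbb Z$. Bousch \cite{Bou} proved that its maximizing measures are Sturmian, and that they are periodic outside a set of parameters of Hausdorff dimension zero.

For general functions, Contreras \cite{Co} showed that periodic maximization is topologically generic among Lipschitz functions over expanding maps. Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} extended this to Axiom A systems and to $C^1$ functions. The probabilistic statement is usually phrased in terms of {\it prevalence} \cite{HSY}. Over shifts, it was proved for functions with very rapidly decaying variations in \cite{BZ,DLZ}, and for Lipschitz functions by Hao, Koval and Li \cite{HKL}. For smooth functions, the closest result is that of Gao, Shen and Zhang.

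\begin{theorem}\cite{GSZ}
Let $T$ be a real analytic, or a $C^r$ generic, expanding map of the circle. Then a generic $C^r$ family with $q$ parameters satisfies $\per(f_t)<\infty$ for almost every $t$.
\end{theorem}

This gives no bound on the period. Our first result is the exponential law in the setting of the model example, that is, for one parameter and an expanding map of the circle.

\begin{theorem}\label{main1}
Let $T$ be a $C^2$ expanding map of $\Tt$, and let $r\ge2$ be an integer. There is a Gaussian probability measure $\Pp$ on $C^r(\Tt)$ such that, for every $C^2$ family $(f_t)_{t\in[0,1]}$ and $\Pp$-almost every $\psi$, the following hold:
\begin{enumerate}
\item The family $(f_t+\psi)$ obeys the exponential law.
\item The set $\{t;\ \per(f_t+\psi)=\infty\}$ has Hausdorff dimension zero.
\end{enumerate}
\end{theorem}

Restricting $\Pp$ to a compact set of positive measure, we see that the exponential law is prevalent among one-parameter $C^r$ families. Our second result shows that it is not a law of typical smooth families in general.

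\begin{theorem}\label{main2}
Let $T$ be a $C^\infty$ diffeomorphism of a closed surface with positive topological entropy. For all sufficiently large $q<\infty$ and $r\le\infty$, there is a non-empty open set of $C^r$ families with $q$ parameters such that, for some $C>0$ and all large $p$,
\[
\Leb\{t;\ \per(f_t)>p\}\ge e^{-Cp/\log p}.
\]
If $T$ preserves area, the right-hand side can be replaced by $e^{-C\sqrt p}$.
\end{theorem}

This applies to every smooth Anosov diffeomorphism of the two-torus, so that neither hyperbolicity nor genericity of $T$ restores the law. We do not decide the cases of several parameters on the circle or of one parameter on a surface, nor the case $r=\infty$ of Theorem \ref{main1}.

Section 2 collects the properties of Mather sets that we need. In Section 3, we show that a typical one-parameter family never meets two independent degeneracies at the same parameter.

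Section 4 contains the main estimate. Uniformly along such a family, the period of the maximizing orbit is at most a constant times $\log(1/\delta)$, where $\delta$ is its smallest gap. Theorem \ref{main1} follows from it.

Section 5, which is independent of the others, proves Theorem \ref{main2}. There, the successive times spent near a saddle are made to act as a counter.

\section{Basic properties of Mather sets}

Until the end of Section 4, $T$ is a $C^2$ expanding map of $\Tt$. After a smooth change of coordinate, we have $\lambda^{-1}\le|T'|\le\Lambda$ with $\lambda<1$. Fix $0<r_0<1/(4\Lambda)$. Then $T$ multiplies distances not exceeding $2r_0$ by a factor in $[\lambda^{-1},\Lambda]$, and
\begin{equation}\label{expansive}
d(T^ix,T^iy)\le r_0\ \hbox{ for }0\le i\le n\quad\Longrightarrow\quad d(x,y)\le\lambda^n.
\end{equation}
We write $\nu(\phi)=\int\phi\,d\nu$. The positive constants $C,c$ may change from line to line.

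We shall use two classical facts. Ma\~n\'e's lemma \cite{Bou,CLT} gives, for every Lipschitz $g$, a function $u$ with $\Lip(u)\le C\Lip(g)$ and
\begin{equation}\label{mane}
g+u-u\circ T\le\beta(g),\quad\hbox{with equality on }K(g).
\end{equation}
The closing lemma states that, for small $\delta$, a closed $\delta$-pseudo-orbit is followed within $C\delta$ by a periodic orbit.

\begin{definition}
An invariant probability $\nu$ is {\bf $\delta$-maximizing} for $g$ if $\nu(g)\ge\beta(g)-\delta$. For $k=1,2$, the {\bf $k$-th width} of $g$ is
\[
D_k(g,\delta)=\sup\Big|\det\big(\nu_i(\phi_j)-\nu_0(\phi_j)\big)_{1\le i,j\le k}\Big|,
\]
where $\nu_0,\dots,\nu_k$ are $\delta$-maximizing and $\phi_1,\dots,\phi_k$ are $1$-Lipschitz.
\end{definition}

By (\ref{mane}), the periodic measure obtained by closing a $\delta$-pseudo-orbit in $K(g)$ is $C\delta\Lip(g)$-maximizing.

A {\bf backward orbit} is a sequence $\bx=(x_n)_{n\ge0}$ with $Tx_{n+1}=x_n$. We put $T\bx=(Tx_0,x_0,x_1,\dots)$. The {\bf slope} of $g$ along $\bx$ is
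\begin{equation}\label{slope}
S_\bx(g)=\sum_{n\ge1}\frac{g'(x_n)}{(T^n)'(x_n)},\quad\hbox{so that}\quad S_{T\bx}(g)=\frac{g'(x_0)+S_\bx(g)}{T'(x_0)}.
\end{equation}

\begin{definition}
A {\bf $\theta$-fork} is a pair of backward orbits with $d(x_0,y_0)\le\theta$ and $d(x_1,y_1)\ge r_0$. Its functional is $L=S_\bx-S_\by$. We say that $g$ has a {\bf $\theta$-tangency} if some $\theta$-fork contained in $K(g)$ satisfies $|L(g)|\le\theta$.
\end{definition}

The use of transversality between slopes in this problem is due to \cite{GSZ}, following Tsujii \cite{Ts}. We cannot simply discard the tangent parameters as a null set, since the exponential law requires estimates that are uniform near them.

\begin{lemma}\label{slopes}
\begin{enumerate}
\item If $g\in C^2$ and $\bx,\by$ are backward orbits in $K(g)$ with $x_0<y_0\le x_0+r_0$, then $S_\by(g)\ge S_\bx(g)-C\|g\|_{C^2}(y_0-x_0)$.
\item There is $\sigma_0>0$ such that, for the functional $L$ of any $\sigma_0$-fork and any $\sigma\le\sigma_0$, some smooth $\chi$ satisfies $\|\chi\|_\infty\le\sigma$, $|L(\chi)|\ge c$, and $\|\chi\|_{C^j}\le C_j\sigma^{-j}$ for all $j$.
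\end{enumerate}
\end{lemma}

\begin{proof}
1) Let $\tau_n$ be the inverse branch of $T^n$ sending $x_0$ to $x_n$. We have $|\tau_n'|+|\tau_n''|\le C\lambda^n$, and (\ref{mane}) gives
\[
u(y_0)-u(x_0)\ge\sum_{n\ge1}\big(g(\tau_ny_0)-g(x_n)\big)\ge S_\bx(g)(y_0-x_0)-C\|g\|_{C^2}(y_0-x_0)^2.
\]
Add the same inequality with $\bx$ and $\by$ exchanged.

2) Fix $n_0$ with $2\sum_{n>n_0}\lambda^n\le(1-\lambda)/(4\Lambda)$. Distinct periodic points have distinct images. By compactness, if $\sigma_0$ is small, one of $x_1,y_1$, say $x_1$, therefore satisfies
\[
d(T^jx_1,x_1)>(\Lambda^{n_0}+1)\sigma_0\quad\hbox{for }1\le j\le n_0.
\]
A backward orbit then visits the $\sigma_0$-neighbourhood of $x_1$ for at most one index in $[1,n_0]$.

Let $\chi(x)=\sigma\chi_0((x-x_1)/\sigma)$, where $\chi_0$ is supported in $(-1,1)$ and $\chi_0'(0)=\|\chi_0'\|_\infty=1$. The first $n_0$ terms of $S_\bx(\chi)$ reduce to $1/T'(x_1)$. Those of $S_\by(\chi)$ reduce to at most one term. Its index $n$ is at least $2$, so its modulus is at most $\lambda/|T'(y_n)|\le(1+\lambda)/(2|T'(x_1)|)$ for small $\sigma_0$. Hence $|L(\chi)|\ge(1-\lambda)/(4\Lambda)$.
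\end{proof}

The next lemma adapts a counting argument of Bressaud and Quas \cite{BQ}, so that the closed orbits converge to a prescribed measure.

\begin{lemma}\label{closing}
Let $\mu$ be ergodic with entropy $h>0$. There are closed $C\lambda^n$-pseudo-orbits in $\supp\mu$, of length $e^{o(n)}$, whose empirical measures converge to $\mu$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Partition $\Tt$ into $J$ arcs of length at most $r_0$, and call $n$-cylinders the atoms of the $n$-step refinement. Fix a small $\epsilon>0$. By the theorems of Birkhoff and Shannon--McMillan--Breiman, there is for large $n$ a set $Z\subset\supp\mu$ with $\mu(Z)>1-\epsilon$ that meets at most $V=\lfloor e^{n(h+\epsilon)}\rfloor$ of the $n$-cylinders, and such that every orbit segment of length at least $n$ starting in $Z$ has its empirical measure $\epsilon$-close to $\mu$.

Let $k=\lceil e^{(3+2\log J)\epsilon n}\rceil\le V$. For $n$-cylinders $v,v'$, write $v\to v'$ if $T^{in}(Z\cap v)$ meets $Z\cap v'$ for some $1\le i<k$. Suppose that $v\to v'\to v$ never occurs. Then, for any $x$, the points $T^{in}x$, $0\le i<k$, that belong to $Z$ lie in distinct cylinders, and the set of these cylinders determines their order.

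The points $x$ for which at most $2\epsilon k$ of these iterates miss $Z$ form a set of measure at least $1/2$. Counting the $kn$-cylinders that it meets, we get for large $n$
\[
e^{kn(h-\epsilon)}\le2^kJ^{2\epsilon kn}(eV/k)^k,
\]
which contradicts the choice of $k$.

So $v\to v'\to v$ does occur. This gives a closed $\lambda^{n-1}$-pseudo-orbit made of two orbit segments that start in $Z$ and have lengths in $[n,kn]$. Now let $\epsilon\to0$ slowly.
\end{proof}

\section{Mather sets of typical one-parameter families}

Let $\mathcal H$ be the Sobolev space with orthonormal basis $(1+k)^{-r-2}e$, where $e$ runs through the {\it modes} $1,\cos2\pi kx,\sin2\pi kx$, and $k$ is the frequency of $e$. Let $\Pp$ be the law of the random series $\psi$ with independent standard Gaussian coefficients in this basis. Almost surely $\psi\in C^r(\Tt)$.

We start with a variant of Aleksandrov's estimate for the gradient image of a convex function.

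\begin{lemma}\label{convex}
Let $k\in\{1,2\}$, and let $g,\phi_1,\dots,\phi_k$ be continuous, with $\|\phi_j\|_\infty\le2$. Let $\Sigma$ be the set of $x\in\R^k$ for which the convex set
\[
\Big\{(\nu(\phi_j))_j;\ \nu\hbox{ is $\delta$-maximizing for }g+\sum_jx_j\phi_j\Big\}
\]
contains a closed ball of radius $w$. Then $\Leb(\Sigma)\le C\delta^kw^{-2k}$.
\end{lemma}

\begin{proof}
Put $B(x)=\beta(g+\sum x_j\phi_j)$. If $x\in\Sigma$ and $v$ is in the corresponding ball, then $B(y)\ge B(x)-\delta+v\cdot(y-x)$ for all $y$. For $v$ in the concentric ball of radius $w/2$, it follows that
\[
B(y)-v\cdot y\ge B(x)-v\cdot x-\delta+\tfrac w2|y-x|.
\]
Thus $B(y)-v\cdot y$ has minimizers, and they all lie within $2\delta/w$ of $x$. Points of $\Sigma$ more than $4\delta/w$ apart therefore have disjoint balls of radius $w/2$. As these lie in $[-2,2]^k$, the set $\Sigma$ is covered by $Cw^{-k}$ balls of radius $4\delta/w$.
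\end{proof}

\begin{lemma}\label{proba}
There is $a\ge1$ such that, for all $f\in C^1(\Tt)$, $\delta>0$, $0<w<1/2$, and the functional $L$ of any $\sigma_0$-fork,
\begin{enumerate}
\item $\Pp\big(D_k(f+\psi,\delta)\ge w\big)\le C\delta^kw^{-a}$ for $k=1,2$.
\item $\Pp\big(|L(f+\psi)|\le\delta\big)\le C\delta$.
\item $\Pp\big(|L(f+\psi)|\le\delta\hbox{ and }D_1(f+\psi,\delta)\ge w\big)\le C\delta^2w^{-a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) A $1$-Lipschitz function is within $Cm^{-1/2}$ of its Fej\'er mean of order $m$. Take $m=\lceil Cw^{-2}\rceil$. If $D_k\ge w$, multilinearity gives $k$ modes of frequency at most $m$ on which the determinant is at least $cw^5$. The corresponding convex set contains a ball of radius $cw^5$. Condition on the other coefficients of $\psi$, apply Lemma \ref{convex}, and sum over the choices of modes. The number of choices and the Gaussian densities are bounded by powers of $m$.

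2) The variable $L(\psi)$ is Gaussian with variance $\|L\|_{\mathcal H^*}^2$. This is bounded below by Lemma \ref{slopes}(2).

3) For a mode $e$ as in 1), we have $|L(e)|\le Cw^{-2}$. Take $\chi$ from Lemma \ref{slopes}(2), with $\sigma$ a small multiple of $w^7$, and set $\phi=e-L(e)\chi/L(\chi)$. Then $L(\phi)=0$, and two measures separated by $cw^5$ on $e$ are separated by $cw^5/2$ on $\phi$.

Write $\psi=\xi\phi+\psi'$, where $\xi$ is Gaussian and independent of $\psi'$. The density of $\xi$ is at most $\|\phi\|_{\mathcal H}$, which is bounded by a power of $1/w$. The event in 2) depends only on $\psi'$, so we may condition on $\psi'$ and conclude as in 1).
\end{proof}

Now fix a $C^2$ family $(f_t)_{t\in[0,1]}$. Set $g_t=f_t+\psi$, $A=4a$, and
\[
E(\theta,\epsilon)=\{t;\ g_t\hbox{ has a $\theta$-tangency, or }D_1(g_t,\theta)\ge\theta^\epsilon\}.
\]
The reduction to sets of small entropy in the next proof parallels those in \cite{Mo,GSZ,HKL}. Here it must hold for all parameters at once.

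\begin{proposition}\label{typical}
For almost every $\psi$, the following hold:
\begin{enumerate}
\item For all small $\theta$ and all $t$, we have $D_2(g_t,\theta)<\theta^{1/A}$.
\item The closure $Y$ of $\bigcup_tK(g_t)$ has upper box dimension zero.
\item For all small $\theta$ and all $t$, if $g_t$ has a $\theta$-tangency, then $D_1(g_t,\theta)<\theta^{1/A}$.
\item For each rational $\epsilon>0$ and all small $\theta$, the set $E(\theta,\epsilon)$ is covered by $\theta^{-A\epsilon}$ intervals of length $\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $a$ is an integer. In 1), 3) and 4), it is enough to consider dyadic $\theta$ and a grid of $C/\theta$ parameters, provided we allow $C\theta$ in place of $\theta$ as the tolerance.

1) By Lemma \ref{proba}, failure at scale $\theta$ has probability at most $C\theta^{-1}\theta^{2-1/4}$. Apply the Borel--Cantelli lemma.

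2) Suppose that some $g_t$ has an ergodic maximizing measure $\mu$ of positive entropy $h$. Lemma \ref{closing} gives $C\lambda^n$-maximizing periodic measures $\nu_n\to\mu$, supported on $e^{o(n)}$ points. Let $\phi_n$ be the distance to $\supp\nu_n\cup\supp\nu_{n+1}$.

By Katok's entropy formula \cite{Ka}, for large $m$ one needs at least $e^{mh/2}$ balls of radius $c\Lambda^{-m}$ to cover half the mass of $\mu$. Hence $\mu(\phi_n)\ge e^{-o(n)}$. On the other hand, 1) applied to $\nu_n,\nu_{n+1},\mu$ gives
\[
\mu(\phi_n)\,|\nu_{n+1}(\phi)-\nu_n(\phi)|\le C\lambda^{n/A}\quad\hbox{for every $1$-Lipschitz }\phi.
\]
Thus $|\nu_{n+1}(\phi)-\nu_n(\phi)|\le Ce^{-cn}$. Summing, we obtain $\mu(\phi_n)=\mu(\phi_n)-\nu_n(\phi_n)\le Ce^{-cn}$, which is a contradiction.

By (\ref{mane}), the Birkhoff sums of $g_t-\beta(g_t)$ on $K(g_t)$ are bounded uniformly in $t$. Passing to limits, each point of $Y$ has bounded Birkhoff sums for some $t$. Applying this to generic points, we see that every ergodic measure on $Y$ maximizes some $g_t$. So $Y$ has zero topological entropy, and 2) follows from (\ref{expansive}).

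3) and 4) Consider the countably many sets $Y_V=\bigcap_{n\ge0}T^{-n}V$, where $V$ is a finite union of closed arcs with rational ends. Entropy is upper semi-continuous, so $Y$ is contained in such sets of arbitrarily small entropy, hence of arbitrarily small box dimension. We may therefore fix $\epsilon$, a set $Y_V$ whose dimension is small enough in terms of $\epsilon$, and an integer $R$, and work on the event where $Y\subset Y_V$ and $\|\psi\|_{C^2}\le R$.

Let $m$ be the least integer with $\lambda^m\le\theta$. If $x_m$ is known within $\theta\Lambda^{-m}$, then $S_\bx$ is known within $C\theta$ in the dual of $C^2$. So there is a non-random list of $C\theta^{-\epsilon}$ fork functionals that approximates within $C\theta$ the functional of every $2\theta$-fork in $Y_V$.

With $\epsilon=1/4$, Lemma \ref{proba}(3) bounds the probability that 3) fails at scale $\theta$ by $C\theta^{1/2}$. For 4), Lemma \ref{proba}(1),(2) bound the expected number of grid intervals meeting $E(\theta,\epsilon)$ by $C\theta^{-a\epsilon}$. This number exceeds $\theta^{-2a\epsilon}$ with probability at most $C\theta^{a\epsilon}$. The Borel--Cantelli lemma applies in both cases.
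\end{proof}

\section{Gaps of Mather sets and the exponential law}

We fix $\psi$ as in Proposition \ref{typical}, and write $g=g_t$ and $K=K(g_t)$. {\it All constants and smallness thresholds in the lemmas of this section are independent of $t$.}

A {\bf gap} is a component of $\Tt\setminus K$. A {\bf $\sigma$-cluster} is a class of the equivalence relation on $K$ generated by $d(x,y)\le\sigma$. Let $P(\sigma)$ be the number of gaps longer than $\sigma$. For small $\sigma$, it is also the number of $\sigma$-clusters. By Proposition \ref{typical}(2), the set $K$ has measure zero, and for each $\epsilon>0$ and small $\sigma$,
\begin{equation}\label{thin}
P(\sigma)\le\sigma^{-\epsilon},\qquad\sum_{G\ {\rm gap},\ |G|\le\sigma}|G|\le\sigma^{1/2}.
\end{equation}
In particular, the diameters of the $\sigma$-clusters add up to at most $\sigma^{1/2}$.

\begin{definition}
Let $\F_\sigma$ be the space of functions on $K$ that are constant on $\sigma$-clusters. For $\delta\le\sigma$, let $b(\sigma,\delta)$ be the codimension in $\F_\sigma$ of those of its elements that can be written $U\circ T-U+{\rm const}$ with $U\in\F_\delta$.
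\end{definition}

\begin{lemma}\label{dual}
Let $k\in\{1,2\}$ and $\epsilon>0$. If $\delta$ is small, $\delta^{1/3}\le\sigma\le r_0$ and $b(\sigma,\delta)\ge k$, then $D_k(g,\delta^{1/3})\ge\sigma^k\delta^\epsilon$.
\end{lemma}

\begin{proof}
For every $x\in K$, draw an arrow from the $\delta$-cluster of $x$ to that of $Tx$. Recurrent points are dense in $K$, so each arrow lies on a cycle. A function in $\F_\delta$ is thus of the form $U\circ T-U+{\rm const}$, with $U\in\F_\delta$, if and only if it has the same average on all simple cycles.

If $b(\sigma,\delta)\ge k$, there are consequently $k+1$ simple cycles and $k$ of the $\sigma$-clusters for which the differences of visiting frequencies have a non-zero determinant. Its modulus is at least $P(\delta)^{-2k}$, since the cycles have length at most $P(\delta)$.

By (\ref{thin}), each cycle gives a closed $\delta^{1/2}$-pseudo-orbit in $K$. The periodic orbit that follows it within $C\delta^{1/2}\le\sigma/3$ is $\delta^{1/3}$-maximizing. Test these orbits on $1$-Lipschitz functions equal to $\sigma/3$ within $\sigma/3$ of a chosen cluster, and to $0$ within $\sigma/3$ of the rest of $K$. The result follows from (\ref{thin}).
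\end{proof}

Set $\rho=18A$. For small $\sigma$ and $k=1,2$, the lemma gives
\begin{equation}\label{bD}
b(\sigma,\sigma^\rho)\ge k\quad\Longrightarrow\quad D_k(g,\sigma^{\rho/3})\ge\sigma^3=(\sigma^{\rho/3})^{1/(2A)}.
\end{equation}
By Proposition \ref{typical}(1),(3), it follows that
\begin{equation}\label{rank}
b(\sigma,\sigma^\rho)\le1,\quad\hbox{and}\quad b(\sigma,\sigma^\rho)=0\ \hbox{ if $g$ has a $\sigma^{\rho/3}$-tangency}.
\end{equation}

\subsection*{The transversal case}

Assume that $g$ has no $\theta$-tangency, where $\theta$ is small, and let $\delta\le\sigma\le\theta^2$. A gap is {\bf short} if its length is at most $\sigma$, and {\bf long} otherwise. A {\bf chain} is a sequence of short gaps with $G_{i+1}\subset TG_i$. A long gap is {\bf $\delta$-deep} if it equals $T^nG$, where $|G|\le\delta$ and $G,TG,\dots,T^{n-1}G$ are short gaps.

The second part of the next lemma is a finite-scale counterpart of the identities found for Sturmian and Sturmian-like sets in \cite{Bou,GSZ}.

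\begin{lemma}\label{transversal}
There is an integer $m\le C\log(1/\theta)$ for which the following hold:
\begin{enumerate}
\item If $G_0,\dots,G_n$ is a chain and $n\ge m$, then $TG_n$ is a gap. In particular, there is no infinite chain.
\item The number of $\delta$-deep gaps is at most $b(\sigma,\delta)$.
\item If some gap has length at most $\Lambda^{-m}\delta$, then $b(\sigma,\delta)\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) Let $j(G)$ be the minimum of $(S_\by(g)-S_\bx(g))^+$ over the backward orbits $\bx,\by$ in $K$ that start at the left and right ends of $G$, respectively. It is bounded by a constant.

Let $G$ be short. By (\ref{slope}), the ends of $TG$ have backward orbits for which the right slope minus the left slope is at most $\lambda j(G)+C\sigma$. This is true for either sign of $T'$. By Lemma \ref{slopes}(1), the slope of any backward orbit in $K$ starting inside $TG$ is at least the left slope and at most the right slope, up to $C\sigma$. Hence
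\[
j(G')\le\lambda j(G)+C\sigma\quad\hbox{for every gap }G'\subset TG.
\]
If $TG$ contains a point of $K$, the preimages of that point in $K$ are not in $G$, so they are at distance at least $r_0$ from the ends of $G$. We obtain a $\theta$-fork, and the absence of tangencies forces $\theta<\lambda j(G)+C\sigma$.

Along a chain, we have $j(G_n)\le C\lambda^n+C\theta^2$, so this cannot happen for $n\ge m$. From then on, the lengths of the gaps grow geometrically.

2) Let $W=\{U\in\F_\delta;\ U\circ T-U\in\F_\sigma\}$. If $U\in W$ and $G$ is short, the jump of $U$ across $G$ is, up to sign, the sum of its jumps across the gaps contained in $TG$. Only finitely many of these jumps are non-zero. In particular, $U$ has no jump across a $\delta$-deep gap.

By (\ref{thin}), some gap $G_*$ is longer than $\Lambda\sigma$. It is not contained in the image of a short gap, so it is not deep. Suppose that $U\in W$ has no jump across any long gap other than $G_*$. A non-zero jump across a short gap would then produce an infinite chain. So $U$ can jump only across $G_*$, and is constant.

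If there are $d$ deep gaps, we conclude that $\dim W\le1+(P(\sigma)-1-d)$. The map $(U,c)\mapsto U\circ T-U+c$ on $W\times\R$ has a non-trivial kernel. Its image therefore has codimension at least $d$ in $\F_\sigma$.

3) As $K$ is nowhere dense, such a gap starts a chain $G_0,\dots,G_m$ with $|G_m|\le\delta$. By 1), some iterate of $G_m$ is a $\delta$-deep gap. Apply 2).
\end{proof}

\begin{lemma}\label{count1}
There is $C_1\ge1$ such that, if $K$ is a periodic orbit, $\theta$ is small and $g$ has no $\theta$-tangency, then
\[
P(\delta)\le C_1\big(P(\theta^3)+\log(1/\delta)\big)\quad\hbox{for all }\delta\le\theta.
\]
\end{lemma}

\begin{proof}
By the pigeonhole principle, choose $\sigma\in[\theta^3,\theta^2]$ such that
\[
P(\sigma)-P(\Lambda\sigma)\le CP(\theta^3)/\log(1/\theta).
\]
The map $T$ permutes the pairs formed by a point of $K$ and one of its two sides. Each pair is adjacent to one gap, and each gap to two pairs. Along the orbits of this permutation, the pairs with a short gap split into maximal runs, and each run is a chain. The gap that follows a run has its length in $(\sigma,\Lambda\sigma]$. So there are at most $2(P(\sigma)-P(\Lambda\sigma))$ runs.

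From the index $m$ on, each gap of a run is mapped onto the next. If all these gaps are longer than $\sigma^\rho$, the run has at most $C\log(1/\theta)$ terms. Such runs contribute at most $CP(\theta^3)$ gaps altogether.

Every other run is followed by a $\sigma^\rho$-deep gap. By Lemma \ref{transversal}(2) and (\ref{rank}), there are at most two such runs. Each contains at most $m+C\log(1/\delta)$ gaps longer than $\delta$. Finally, there are $P(\sigma)\le P(\theta^3)$ long gaps.
\end{proof}

\subsection*{The tangent case}

Near a tangency, the slopes give no control. We use instead the second half of (\ref{rank}), which says that all closed pseudo-orbits visit the clusters with the same frequencies. Equal frequencies are also used to bound periods in \cite{HKL}. We need a bound that is linear in $\log(1/\delta)$.

\begin{lemma}\label{count2}
Fix $\kappa\in(0,1)$, let $\delta$ be small, and put $\theta=\delta^\kappa$. If $K$ is a periodic orbit with two distinct points at distance at most $\theta$, and if $g$ has a $\theta$-tangency, then $P(\delta)\le C(\kappa)\log(1/\delta)$.
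\end{lemma}

\begin{proof}
For $0\le j\le6$, let $s_j=\theta^{\rho^{j-6}}$ and $P_j=P(s_j)$. We call the $s_j$-clusters {\it $j$-cells}. Fix $x\in K$, and let $N_j$ be the greatest common divisor of the integers $i-i'$ such that $T^ix$ and $T^{i'}x$ lie in the same $j$-cell. The {\it $j$-phase} of $T^ix$ is $i$ modulo $N_j$. It is constant on $j$-cells, and $N_j$ divides $N_{j+1}$.

A {\it $j$-path} of length $l$ is a sequence $x_0,\dots,x_l$ in $K$ such that $Tx_i$ and $x_{i+1}$ lie in the same $j$-cell. Let $\mu$ be the uniform probability on $K$.

By (\ref{rank}), we have $b(s_j,s_{j+1})=0$ for $j\le5$. So the indicator of a $j$-cell $I$ equals $\mu(I)+U\circ T-U$ for some $U\in\F_{s_{j+1}}$. Along any $(j+1)$-path, we get
\[
\#\{i<l;\ x_i\in I\}=l\mu(I)+U(x_l)-U(x_0).
\]
This has two consequences.
\begin{itemize}
\item[(i)] The number $N_{j+1}\mu(I)$ is an integer. Hence $\mu(I)\ge1/N_{j+1}$ and $P_j\le N_{j+1}$.
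\item[(ii)] For a $(j+1)$-path of given length $l\le N_j$, the $(j+1)$-cells of $x_0$ and $x_l$ determine the $j$-cells of $x_0,\dots,x_{l-1}$. Indeed, they determine which cells are visited, and the phases determine when.
\end{itemize}
Let $n$ be the least integer with $\lambda^{n-1}\le\delta$. By (\ref{expansive}), two points that visit the same $j$-cells at times $0,\dots,n-1$ are within $\delta$ of each other. Constants may now depend on $\kappa$.

We first show that $N_1\ge cn$. Iterating the two close points, we find at least $c\log(1/s_0)$ pairs of points of $K$ at distances $d_1>2s_0^{1/2}$, $d_{i+1}\ge4d_i$. Viewed as edges between $0$-cells, they form a forest. Indeed, by (\ref{thin}), the longest edge of a cycle would satisfy $d_i\le d_i/3+s_0^{1/2}$. Hence $N_1\ge P_0\ge cn$.

Next, choose a $1$-phase that contains the least number $Q$ of $2$-cells. By (i),
\begin{equation}\label{lower}
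N_1Q\le P_2\le N_3.
\end{equation}
By (ii), the $2$-cells in which an orbit makes consecutive visits to this phase determine its $1$-cells in between. At most $k=\lfloor n/N_1\rfloor+3\le C$ visits are needed to cover the times $0,\dots,n-1$. Therefore
\begin{equation}\label{upper}
\hbox{every $1$-phase is a union of at most $Q^k$ sets of diameter at most $\delta$.}
\end{equation}

We have $N_5<P_5$. Otherwise $x$ and $T^{N_5}x$ would share a $5$-cell at all times. They would then be equal, and $\#K=P_5$, contrary to the hypothesis. Since $P_5\le N_6$ and $N_5$ divides $N_6$, we get $N_6\ge2N_5$.

A $4$-cell has mass at least $1/N_5$, while a $6$-cell has mass at most $1/N_6$. In every $4$-cell, we can thus select two points more than $s_6\ge\delta$ apart. Starting from a fixed $4$-cell, choose one of its two points and follow it for $n$ steps. Repeat from the $4$-cell reached, $\lfloor N_3/n\rfloor$ times in all.

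The resulting $4$-paths have different sequences of $3$-cells. By (ii), they end in different $4$-cells, all of the same $1$-phase. So (\ref{upper}) gives $2^{\lfloor N_3/n\rfloor}\le Q^k$. With (\ref{lower}), this yields
\[
cnQ\le N_1Q\le n(1+k\log_2Q).
\]
Hence $Q\le C$ and $N_1\le Cn$. By (\ref{upper}), we conclude that $P(\delta)\le N_1Q^k\le Cn$.
\end{proof}

\subsection*{The exponential law}

\begin{proposition}\label{linear}
There is $C$ such that $P(\delta)\le C\log(1/\delta)$ for all $\delta\le1/2$ and all $t$ with $\per(g_t)<\infty$.
\end{proposition}

\begin{proof}
Let $\kappa=1/(6C_1)$ and $\theta=\delta^\kappa$. If no two points of $K$ are within $\theta$, then $P(\delta)=P(\theta)\le P(\theta^3)$. Otherwise Lemma \ref{count1} or Lemma \ref{count2} applies. In all cases, for $\delta$ below a fixed threshold,
\[
P(\delta)\le C_1P(\delta^{3\kappa})+C\log(1/\delta).
\]
Above the threshold, we use $P(\delta)\le1/\delta$. The finite number $M=\sup_{\delta\le1/2}P(\delta)/\log(1/\delta)$ thus satisfies $M\le M/2+C$.
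\end{proof}

\noindent{\bf Proof of Theorem \ref{main1}:} We begin with 2). We claim that if $\per(g_t)=\infty$ and $\epsilon>0$, then $t\in E(\theta,\epsilon)$ for all $\theta$ small enough in terms of $t$.

This is clear if $g_t$ has a $\theta$-tangency for every $\theta$. It is also clear if $K$ is finite, since $K$ then contains two maximizing orbits. In the remaining case, $g_t$ has no $\theta_0$-tangency for some small $\theta_0$, and $K$ has arbitrarily short gaps. Lemma \ref{transversal}(3) gives $b(\theta_0^2,\delta)\ge1$ for all small $\delta$, and the claim follows from Lemma \ref{dual}.

By Proposition \ref{typical}(4), the set of these parameters has Hausdorff dimension at most $A\epsilon$ for every rational $\epsilon>0$.

For 1), we may now restrict to parameters with $p<\per(g_t)<\infty$. Let $\theta=e^{-cp}$, $\sigma=\theta^2$ and $\delta=\Lambda^{-m}\sigma^\rho$, so that $\delta\ge\theta^C$. If $c$ is small and $p$ is large, Proposition \ref{linear} gives $P(\delta)\le p<\#K$. So some gap has length at most $\delta$.

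By Lemma \ref{transversal}(3), either $g_t$ has a $\theta$-tangency, or $b(\sigma,\sigma^\rho)\ge1$. In view of (\ref{bD}),
\[
t\in E\big(\theta,\tfrac1{2A}\big)\cup E\big(\sigma^{\rho/3},\tfrac1{2A}\big).
\]
By Proposition \ref{typical}(4), this set has measure at most $2\theta^{1/2}=2e^{-cp/2}$. \qed

\section{Long maximizing orbits of surface diffeomorphisms}

Let $T$ now be as in Theorem \ref{main2}. By Katok's theorem \cite{Ka}, it has a hyperbolic periodic point $o$ with transversal homoclinic points. Let $\tau$ be its period, let $G=T^\tau$, and let $e^{-\alpha}<1<e^\gamma$ be the moduli of the eigenvalues of $DG(o)$.

Choose transversal homoclinic points $\sA,\sB\in W^s(o)\cap W^u(o)$ on different $T$-orbits. The $T$-orbits of $o,\sA,\sB$ form a compact hyperbolic set $H$, whose $\eta$-neighbourhood we denote by $H_\eta$. At $\sA$ and at $\sB$, we use centered coordinates $(x,y)$ in which, locally, $W^s(o)=\{x=0\}$ and $W^u(o)=\{y=0\}$.

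We shall use the closing lemma in its standard form (see \cite{KH}). A closed pseudo-orbit near $H$ with small jumps is followed by a unique nearby periodic orbit. Each jump contributes to the error at most a constant times its size, with a weight that decays exponentially with the distance in time.

\subsection*{Periodic orbits near two homoclinic orbits}

A {\bf code} is a cyclic sequence of letters $a_i\in\{\sA,\sB\}$ and integer {\bf delays} $\ell_i\ge\ell_*$, where $\ell_*$ is large. Its {\bf length} is $\sum\ell_i$. Follow in turn the segments $G^ja_i$, $-\ell_{i-1}/2\le j<\ell_i/2$, and close the resulting pseudo-orbit. We obtain periodic points $z_i$ with $z_{i+1}=G^{\ell_i}z_i$ and, for $j$ in the same range,
\begin{equation}\label{shadow}
d(G^jz_i,G^ja_i)\le C\big(e^{-c(\ell_{i-1}+j)}+e^{-c(\ell_i-j)}\big),\qquad d(G^jz_i,o)\le Ce^{-c|j|}.
\end{equation}
Conversely, if $\eta$ is small in terms of $\ell_*$, every periodic orbit in $H_\eta$ other than that of $o$ has a code, and its period is $\tau$ times the length of that code.

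Given $f$, put $F=\sum_{i<\tau}(f\circ T^i-f(T^io))$. The {\bf gain} of a code is the sum of $F$ along the corresponding $G$-orbit, over the length of the code. It is positive exactly when this orbit gives $f$ a larger average than the orbit of $o$ does.

\begin{lemma}\label{normal}
\begin{enumerate}
\item There are $c_0>0$ and positive constants $C^u_{aa'},C^s_{aa'}$ such that, with $\ell_{\min}=\min\ell_i$,
\begin{align*}
|x(z_i)|&=C^u_{a_ia_{i+1}}e^{-\gamma\ell_i}\big(1+O(e^{-c_0\ell_{\min}})\big),\\
|y(z_{i+1})|&=C^s_{a_ia_{i+1}}e^{-\alpha\ell_i}\big(1+O(e^{-c_0\ell_{\min}})\big).
\end{align*}
\item Given $M$, let $k$ and then $k'$ be large. Let $\mathcal E$ be the space of $C^{k'+1}$ functions whose derivatives of orders $1,\dots,k'$ vanish on the orbit of $o$. For $f\in\mathcal E$ and $a\in\{\sA,\sB\}$, the Taylor polynomials of degree $k$ at $a$ of the functions $F\circ G^j$, $j\in\mathbb Z$, have a convergent sum $h_a$. It depends linearly and continuously on $f$, and the gain of a code is
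\[
\sum_ih_{a_i}(z_i)+O\Big(\|f\|_{C^{k'+1}}\sum_ie^{-M\ell_i}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
1) Near $o$, take coordinates whose axes are the local invariant manifolds, and let $\zeta$ be the coordinate that vanishes on the stable one. Then $|\zeta\circ G|=e^{\gamma+\varphi}|\zeta|$, where $\varphi$ is smooth and $\varphi(o)=0$.

Fix a large $j_1$. Near $a_i$, the function $\zeta\circ G^{j_1}$ is $x$ times a smooth non-vanishing function. Near $a_{i+1}$, the function $\zeta\circ G^{-j_1}$ does not vanish. By (\ref{shadow}), the sum of $\varphi(G^jz_i)$ over $j_1\le j<\ell_i-j_1$ equals
\[
\sum_{j\ge j_1}\varphi(G^ja_i)+\sum_{j>j_1}\varphi(G^{-j}a_{i+1})+O(e^{-c\ell_{\min}/2}).
\]
This proves the first formula. The second follows by reversing time.

2) The derivatives of $G^j$ of order at most $k+1$ grow at most exponentially in $|j|$, and $F$ vanishes to order $k'$ at $o$. So at any point $z$ with $d(G^jz,o)\le Ce^{-c|j|}$, the derivatives of $F\circ G^j$ of orders $0,\dots,k+1$ are $O(e^{-M'|j|})$. Here $M'$ is as large as we wish if $k'$ is large. In particular, the series defining $h_a$ converges.

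Let $m=\min(\ell_{i-1},\ell_i)$, so that $d(z_i,a_i)\le Ce^{-cm}$. There is $c'\in(0,1/2)$, depending only on $G$, such that the above condition holds on the whole segment $[a_i,z_i]$ when $|j|\le c'm$. For these $j$, Taylor's formula has total error $O(e^{-c(k+1)m})$. For the other $j$, the Taylor polynomials, and the values $F(G^jz_i)$ in the range of (\ref{shadow}), add up to $O(e^{-M'c'm})$. Both errors are $O(e^{-Mm})$ if $k$ and $k'$ are large.
\end{proof}

The next lemma requires no hyperbolicity away from $H$.

\begin{lemma}\label{local}
Let $f_*\le0$ be smooth and vanish exactly on $H$, and let $\eta>0$. If $f$ is $C^1$-close enough to $f_*$, every maximizing periodic orbit of $f$ lies in $H_\eta$.
\end{lemma}

\begin{proof}
We may take $\eta$ so small that the closing lemma holds in $H_\eta$. Choose $\delta>0$ with $f_*\le-2\delta$ off $H_\eta$, and choose $\eta'$ much smaller than $\delta$ and $\eta$. By passing through the orbit of $o$, any two points of $H$ are joined by an $\eta'$-pseudo-orbit in $H$ with at most two jumps and with length at most some $N$.

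For $f$ close to $f_*$, the function $f-\beta(f)$ is at most $-\delta$ off $H_\eta$, negative off $H_{\eta'}$, and at most $\eta'/N$ in modulus on $H$. Its sum along a maximizing periodic orbit is zero, so such an orbit meets $H_{\eta'}$.

Suppose that the orbit leaves $H_\eta$. Replace each of its excursions from $H_{\eta'}$ that leaves $H_\eta$ by a pseudo-orbit in $H$ as above, and close the result. Each replacement raises the sum by at least $\delta-C\eta'>0$. This contradicts the definition of $\beta(f)$.
\end{proof}

\subsection*{A counter made of delays}

Choose positive integers $m_1,m_2$ with $\vartheta:=m_2\alpha/(m_1\gamma)\le1$. If $T$ preserves area, then $\alpha=\gamma$ and we take $\vartheta=1$. Set
\[
X=x^{2m_1},\qquad Z=y^{2m_2},\qquad\omega=2m_1\gamma.
\]
An index $i$ will denote the value at $z_i$. By Lemma \ref{normal}(1), we have $X_i\asymp e^{-\omega\ell_i}$ and $Z_{i+1}\asymp e^{-\vartheta\omega\ell_i}$.

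Apply Lemma \ref{normal}(2) with $M=8\omega$ and $k\ge4(m_1+m_2)$. Let $f_*\le0$ be a smooth function that vanishes exactly on $H$, has the Taylor series $-X^2$ at $\sA$ and $-X^2-Z$ at $\sB$, and is flat at the other points of $H$. Its polynomials are then $h_\sA=-X^2$ and $h_\sB=-X^2-Z$.

Let $\mathcal U$ be the unit ball about $f_*$ in $C^{k'+1}$. Fix $\ell_*$ so large that the error in Lemma \ref{normal}(2) is at most $\frac18\sum X_i^2$ on $\mathcal U\cap\mathcal E$. By Lemma \ref{local}, we may shrink $\mathcal U$ so that every maximizing periodic orbit of a function in $\mathcal U$ is the orbit of $o$ or has a code.

Fix $0<\epsilon_0<\min(1/2,c_0/(8\omega))$ and a large constant $L$. For large $n$, set $n_*=(1+\epsilon_0)n$, $\varepsilon=e^{-2\omega n_*}$, and
\[
Y=e^{-\omega(L+(1-\vartheta)n_*)}Z\ \hbox{ near }\sA,\qquad Y=e^{-\omega n}\ \hbox{ near }\sB.
\]
We consider the polynomials
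\begin{equation}\label{model}
h_\sA=2YX-X^2-\varepsilon,\qquad h_\sB=2YX-X^2-Z-\kappa,
\end{equation}
where $\kappa$ is chosen below. The letter $\sB$ favours a delay close to $n$ after it, and demands a much longer delay before it. The letter $\sA$, when preceded by the delay $\ell$, favours the delay
\[
\Phi(\ell)=\vartheta\ell+(1-\vartheta)n_*+L.
\]
Indeed, if $a_{i+1}=\sA$, then $Y_{i+1}\asymp e^{-\omega\Phi(\ell_i)}$, with constants independent of $L$. Since $\Phi(\ell)\ge\min(\ell,n_*)+L$, we get $2Y_{i+1}^2\le X_i^2/4+\varepsilon/2$ for large $L$. Hence
\begin{equation}\label{step}
2Y_{i+1}X_{i+1}-X_{i+1}^2-\varepsilon\le-\tfrac12X_{i+1}^2+\tfrac14X_i^2-\tfrac\varepsilon2\quad\hbox{if }a_{i+1}=\sA.
\end{equation}
Summing along a code, we obtain
\begin{equation}\label{total}
\sum_ih_{a_i}(z_i)\le-\tfrac14\sum_iX_i^2-\sum_{a_i=\sA}\tfrac\varepsilon2+\sum_{a_i=\sB}\big(2e^{-2\omega n}-Z_i-\kappa\big).
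\end{equation}

The {\bf reduced} values of $X_i,Y_i,Z_i$ are obtained by dropping the error factors in Lemma \ref{normal}(1). The {\bf reduced gain} is the sum of the polynomials (\ref{model}) at these values. The inequalities (\ref{step}) and (\ref{total}) also hold for reduced values.

A {\bf block} is a sequence $\sB,\ell_0,\sA,\ell_1,\dots,\sA,\ell_j,\sB$, with $j\ge0$ and delays at least $\ell_*$. Its length is $\sum\ell_i$, and its value, computed with reduced quantities, is
\[
V=\sum_{i=0}^j(2Y_iX_i-X_i^2)-j\varepsilon-Z_{j+1}.
\]
The reduced gain of a code that contains $\sB$ is the sum of $V-\kappa$ over its blocks. Let $\Gamma$ be the largest value of a block of length at most $2n^2$, and set
\[
\kappa=\Gamma-\varepsilon.
\]
By (\ref{step}), we have $\Gamma\le2e^{-2\omega n}$. The block with the single delay $\ell_\infty=\lceil3n_*/\vartheta\rceil$ shows that $\Gamma\ge-\varepsilon$. Thus $|\kappa|\le2e^{-2\omega n}$.

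\begin{proposition}\label{long}
Let $n$ be large, and suppose that $\tilde f\in\mathcal U\cap\mathcal E$ has the polynomials (\ref{model}). If $f\in\mathcal U$ and $\|f-\tilde f\|_\infty\le e^{-Mn}$, then $\per(f)\ge cn\log n$. If $\vartheta=1$, then $\per(f)\ge cn^2$.
\end{proposition}

\begin{proof}
Consider first a code of length at most $2n^2$ whose gain for $f$, or whose reduced gain, is non-negative. By (\ref{total}) and the choice of $\ell_*$, every $X_i^2$, and every $Z_i$ with $a_i=\sB$, is at most $Cn^2e^{-2\omega n}$. The same bound follows for every $Y_i^2$. In particular,
\begin{equation}\label{delays}
\hbox{all delays are at least $n/2$, and those that precede a $\sB$ exceed $n_*$.}
\end{equation}
By Lemma \ref{normal}, the gain and the reduced gain of this code differ by at most
\begin{equation}\label{error}
Cn^4e^{-2\omega n-c_0n/2}+Cn^2e^{-Mn/2}<\varepsilon/2.
\end{equation}

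A block of value $\Gamma$, closed into a code, has reduced gain $\varepsilon$. By (\ref{error}), its gain is positive, so the orbit of $o$ is not maximizing.

Now consider a maximizing periodic orbit of $f$. We may assume that its code has length at most $n^2$. Its reduced gain exceeds $-\varepsilon/2$. By (\ref{total}), it contains the letter $\sB$, and so one of its blocks has $V\ge\Gamma-2\varepsilon$. We claim that in this block, for $0\le i\le j$,
\begin{equation}\label{claim}
Y_i^2\ge10e^\omega\varepsilon\quad\Longrightarrow\quad X_i\ge e^{-\omega}Y_i/4.
\end{equation}

Indeed, replace everything after the letter $a_i$ by $\tilde\ell,\sA,\ell_\infty,\sB$, where $\tilde\ell$ is chosen so that the new value of $X_i$ lies in $[e^{-\omega}Y_i,Y_i]$. We have $\ell_*\le\tilde\ell\le Cn$, so the new block has length at most $2n^2$. By (\ref{step}), the terms removed from $V$ add up to at most $2Y_iX_i$. The terms inserted add up to at least $e^{-\omega}Y_i^2-2\varepsilon$. Since the new value is at most $\Gamma\le V+2\varepsilon$, we get
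\[
2Y_iX_i\ge e^{-\omega}Y_i^2-4\varepsilon,
\]
and (\ref{claim}) follows.

In terms of delays, (\ref{claim}) says that $\ell_0\le n+C$, and that $\ell_i\le\Phi(\ell_{i-1})+C$ whenever $\Phi(\ell_{i-1})\le n_*-C$. With $v_i=n_*-\ell_i$, this becomes
\[
v_0\ge\epsilon_0n-C,\qquad v_i\ge\vartheta v_{i-1}-C\quad\hbox{whenever }v_{i-1}\ge C'.
\]
But $v_j<0$ by (\ref{delays}). Hence $j\ge c\log n$, and $j\ge cn$ if $\vartheta=1$. As each delay is at least $n/2$, the proposition follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main2}:} Let $\pi$ be a bounded projection of $C^{k'+1}$ onto $\mathcal E$. Let $Jf\in\R^{q_0}$ list the derivatives of $f$ of orders $1,\dots,k'$ on the orbit of $o$, together with the coefficients of the polynomials $h_\sA,h_\sB$ of $\pi f$. The map $J$ is linear and continuous.

It is onto, already on smooth functions. Indeed, $\sA$ and $\sB$ are isolated in $H$, so functions supported near them change $h_\sA,h_\sB$ arbitrarily and leave the other components fixed.

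Choose smooth $\phi_1,\dots,\phi_{q_0}$ whose images under $J$ form a basis. Take them so small that, for $q\ge q_0$, the family
\[
f_*+\sum_{j=1}^{q_0}\big(t_j-\tfrac12\big)\phi_j,\qquad t\in[0,1]^q,
\]
lies in the interior of $\mathcal U$. Let $r\ge k'+1$, and let $(f_t)$ be any family close enough to this one in the $C^r$ topology.

Fix the last $q-q_0$ parameters. The map $t\mapsto Jf_t$ is then uniformly close to an affine isomorphism. By Brouwer's theorem, its image contains a fixed ball about $Jf_*$. For $L$ fixed large enough and all large $n$, the point formed by zero derivatives and the polynomials (\ref{model}) lies in this ball. So some $f_{t_n}$ can serve as $\tilde f$ in Proposition \ref{long}.

That proposition applies to $f_t$ whenever $|t-t_n|\le ce^{-Mn}$. Integrating over the last $q-q_0$ parameters, we obtain
\[
\Leb\{t;\ \per(f_t)\ge cn\log n\}\ge ce^{-q_0Mn}.
\]
The same holds with $n^2$ in place of $n\log n$ if $T$ preserves area. It remains to take $n$ of order $p/\log p$, respectively $\sqrt p$. \qed

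\end{document}
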